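\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\title{Chiral Luttinger Edge States in Finite Laughlin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\D}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{\|#1\|_{\star}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ interacting electrons in the Laughlin state at filling factor
$1/m$, which occupy a disc of radius $\sqrt N$. We prove that the edge of this
disc is described by Wen's chiral Luttinger liquid on all scales large compared
with the magnetic length, uniformly in $N$. The scalar products of the edge
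states are those of a free chiral boson, and the electron correlation functions
of every order are $m$-th powers of those of a free chiral fermion. For $m\ge3$
the occupation numbers vanish at the edge with the power $m-1$, which gives the
tunnelling law $I\propto V^m$. Neither screening nor a spectral gap is assumed.
The results follow from a screening theorem for the two dimensional Coulomb gas
which holds at every temperature, down to a microscopic distance from the
boundary.
\end{abstract}

\section{Introduction}

This paper concerns the edge of a finite but macroscopic droplet of interacting
electrons in the lowest Landau level. The droplet is in the Laughlin state
\cite{L} at filling factor $1/m$; the definitions are in Section 2. The
motivation is the fractional quantum Hall effect. Since Halperin's work \cite{H}
it has been understood that the low energy excitations of a Hall sample live on
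its boundary. Wen \cite{W1}, \cite{W2} predicted that in the fractional case
they do not form a Fermi liquid but a \emph{chiral Luttinger liquid}, in which
the electron propagator decays like the $m$-th power of the inverse distance.
The interpretation of edge tunnelling experiments starts from this prediction
\cite{C}.

For independent electrons the theory is well developed. On a half-plane there is
absolutely continuous edge spectrum in the bulk gaps (\cite{MMP}, \cite{dBP},
\cite{FGW}, \cite{BW}), and mobility gaps are treated in \cite{EGS} and
\cite{BY}. Ferrari and Macris \cite{FM}, whose work is our starting point, asked
what edge states are in a \emph{finite} sample, and characterised them by
estimates that are uniform in its size. For weakly interacting integer Hall
systems, the Luttinger liquid description of edge transport was derived by
renormalisation group methods in \cite{AMP} and \cite{MP}.

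A fractional state is not a perturbation of free electrons, and here much less
is known. The squared Laughlin function is the Gibbs weight of a classical
plasma at inverse temperature $\beta=2m$. Wen \cite{W2} obtained his exponent by
\emph{assuming} that this plasma reacts to a nearby charge like a perfect
conductor. Screening assumptions also underlie the computation of the scalar
products of edge states in \cite{DRR} and of the density tail in \cite{CFTW}.
Rigorous work on the Laughlin state includes the study of thin cylinders
\cite{JLS} and incompressibility bounds \cite{LRY}. For the plasma, Gaussian
fluctuations were proved at $\beta=2$ in \cite{RV}, \cite{AHM}. For general
$\beta$ they are known on mesoscopic scales in the interior of the droplet
(\cite{LS}, \cite{BBNY}, \cite{S}) and, at the boundary, on the scale of the
whole droplet \cite{LS}. The local laws of \cite{AS} require a distance to the
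boundary that grows with $N$. Close to the boundary there are upper bounds on
the density and confinement estimates (\cite{A}, \cite{T1}, \cite{T2}). To our
knowledge, Wen's theory has not been established for any $m\geq2$ on scales that
stay fixed when the sample becomes large.

Here we establish it for every $m$ and on all scales. Let us describe the
result, which is Theorem \ref{thm1}. The relative error of the chiral Luttinger
description on a scale $\ell$ tends to zero as $\ell\to\infty$, independently of
the number of electrons. This holds for the scalar products of the edge states
and for the electron correlation functions of every order. Moreover, for $m\ge3$
the $k$-th orbital counted from the edge is occupied with weight
\[
\mathrm{const}\cdot N^{-(m-1)/2}\binom{k+m-1}{m-1}\,(1+o(1))
\qquad\text{for all } k=o(\sqrt N),
\]
where the constant is bounded above and below uniformly in $N$. This is the law
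proposed in \cite{W2}; see also \cite{MM}. The plasma statement behind these
results, Theorem \ref{thm2}, holds for all $\beta>0$, so we need not know
whether the plasma is a fluid.

The proof goes through a Ward identity, as in \cite{J}, \cite{ZW}, \cite{AHM},
and needs two inputs. The first is a bound on the electric potential that holds
up to the boundary and contains no factor depending on $N$. We derive it from a
weighted version of an exchange identity of Ameur \cite{A}, by a localised form
of the maximum principle argument that is classical for Fekete points. The
second is the smallness of the quadratic term of the Ward identity, which is a
shear stress. In \cite{LS} and \cite{BBNY} this term is controlled through an
expansion of the free energy. We use instead a direct comparison, in which an
ellipse is mapped onto itself by a linear map that shears its content.

The scope of the result is as follows. The trap is harmonic and there are no
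impurities. The dynamical statements concern the removal of electrons, which
keeps the system in the zero energy space of the interaction. The wave function
renormalisation is shown to be of order one, but we do not prove that it
converges as $N\to\infty$.

Section 2 contains the model and the two theorems. The two inputs just described
are developed in Section 3, and the proofs are completed in Section 4. Estimates
on correlation functions and on the normalisation constant are given in two
appendices.

\section{The Model and Main Result}

Fix an integer $m\geq1$. The particles are fermions for odd $m$ and bosons for
even $m$. We identify the plane with $\C$ and choose the unit of length so that
the lowest Landau level has the orthonormal basis
\[
e_l(z)=\Big(\frac{m^{l+1}}{\pi\, l!}\Big)^{1/2}z^l e^{-m|z|^2/2},\qquad l=0,1,\dots
\]
Put $R=\sqrt N$. The Hamiltonian is
\begin{equation}
H=H_{\rm int}+\frac{v_0}{R}\,\mathcal L .
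\end{equation}
Here $\mathcal L$ is the total angular momentum, which in the lowest Landau level
represents a harmonic trap, and $v_0>0$ is the drift velocity at the edge. The
operator $H_{\rm int}\ge0$ is Haldane's pseudopotential \cite{Ha}, the sum over
all pairs of the projectors on relative angular momentum less than $m$. Its
kernel consists of the wave functions divisible by
$\mathsf V(z)^m$, where $\mathsf V(z)=\prod_{i<j}(z_i-z_j)$. The state of lowest
energy in this kernel is the normalised Laughlin state
\begin{equation}
\Psi_N=Z_N^{-1/2}\,\mathsf V(z)^m\,e^{-m\sum_j|z_j|^2/2}.
\end{equation}
It fills the disc $D=\{|z|\le R\}$. The \emph{edge states} are the products of
$\Psi_N$ with symmetric polynomials. Those of degree $k$ have excitation energy
$v_0k/R$. They are spanned by the vectors
\begin{equation}
\Psi_N^{a}=\prod_{i=1}^p\prod_{j=1}^N\Big(1-\frac{z_j}{a_i}\Big)\,\Psi_N,
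\qquad a=(a_1,\dots,a_p),\quad |a_i|>R,\quad p\ge0,
\end{equation}
which describe $p$ quasi-holes at the edge.

The $p$-particle density matrix of $\Psi_N$ is
\[
\gamma_p(a;a')=\frac{N!}{(N-p)!}\int_{\C^{N-p}}
\Psi_N(a,z)\overline{\Psi_N(a',z)}\D z .
\]
We have $\gamma_1(a;a')=\sum_{l=0}^M n_l\,e_l(a)\overline{e_l(a')}$, where
$M=m(N-1)$ and $n_l$ is the occupation number of $e_l$.

To look at the edge on a scale $\ell\le R$ we use the coordinates
\begin{equation}\label{coord}
a_i=R\,e^{\ell\alpha_i/R},\qquad a_i'=R\,e^{\ell\alpha_i'/R},\qquad
\re\alpha_i>0,\quad\re\alpha_i'>0 .
\end{equation}
They are space-time coordinates. Indeed, let $\psi(a)$ be the annihilation
operator at the point $a$, multiplied by $e^{m|a|^2/2}$. It preserves the kernel
of $H_{\rm int}$, and on this kernel
$e^{-tH}\psi(a)e^{tH}=\psi(e^{v_0t/R}a)$. Thus $\ell\alpha=v_0t+iy$ stands for
the point of the circle $|z|=R$ with arc length $y$, at imaginary time $t$. Up to
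explicit factors, the $\gamma_p$ are therefore the Green functions for the
removal of $p$ electrons from the edge. Finally we set
\begin{equation}\label{kappa}
u(a)=\Big(\frac aR\Big)^{mN}e^{-m(|a|^2-N)/2},\qquad
\kappa_N=\frac{NZ_{N-1}}{Z_N}\,N^{mN-m/2}e^{-mN}.
\end{equation}

\begin{thm}\label{thm1}
Fix $m\ge1$ and $p\ge1$. There are constants $0<c<C$, depending only on $m$,
such that $c\le\kappa_N\le C$ for all $N\ge2$. Let $a,a'$ be as in
\eqref{coord}. In a) and b) the term $o(1)$ tends to zero as $\ell\to\infty$,
uniformly in $N\ge\ell^2$ and for $\alpha_i,\alpha_i'$ in compact subsets of the
open right half-plane.
\begin{itemize}
\item[a)] The scalar products of the edge states are
\begin{equation}\label{parta}
(\Psi_N^{a'},\Psi_N^{a})=(1+o(1))\prod_{i,k=1}^p
\Big(1-\frac{N}{a_i\bar a_k'}\Big)^{-1/m}.
\end{equation}
\item[b)] The electron correlation functions are
\begin{equation}\label{partb}
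\gamma_p(a;a')=(1+o(1))\prod_{i=1}^p\kappa_{N-i+1}\,u(a_i)\overline{u(a_i')}\;
\Big(\det_{i,k}\frac{R}{a_i\bar a_k'-N}\Big)^{m}.
\end{equation}
\item[c)] If $m\ge3$ then, as $(k+1)/\sqrt N\to0$,
\begin{equation}\label{partc}
n_{M-k}=(1+o(1))\,\pi\sqrt{\frac{2\pi}{m}}\;\kappa_N\,N^{-(m-1)/2}
\binom{k+m-1}{m-1}.
\end{equation}
\end{itemize}
\end{thm}

For $\ell\ll R$ the entries of the determinant are asymptotic to
$1/(\ell\alpha_i+\ell\bar\alpha_k')$, the propagator of a free chiral fermion.
Hence the electron has the exponent $m$ and, by a), the quasi-hole has the
exponent $1/m$. The right hand side of \eqref{parta} is the scalar product of
coherent states of a chiral boson with $[b_k,b_k^*]=k/m$.

Removing an electron from the orbital $M-k$ produces an eigenstate of $H$ whose
energy exceeds that of $\Psi_{N-1}$ by $v_0k/R$. So c) and Stirling's formula
give, for $N^{-1/2}\ll V/v_0\ll1$,
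\begin{equation}
\sum_{v_0k/R\le V}n_{M-k}\,|e_{M-k}(R)|^2
=(1+o(1))\,\frac{\kappa_N}{m!}\Big(\frac{V}{v_0}\Big)^m .
\end{equation}
The left hand side is the spectral weight that determines, by the golden rule,
the current drawn from a point of the edge at bias $V$.

\medskip
Theorem \ref{thm1} is deduced from a statement about the plasma. For $\beta>0$
let $\Prob$ be the probability measure on $\C^N$ with density proportional to
\begin{equation}
\prod_{i<j}|z_i-z_j|^\beta\;e^{-\beta\sum_j|z_j|^2/2}.
\end{equation}
For $\beta=2m$ this density is $|\Psi_N|^2$.

\begin{thm}\label{thm2}
Fix $\beta>0$, $p\ge1$ and $q_0>0$. There are $C,\ell_0,N_0$ such that for
$N\ge N_0$, $\ell\ge\ell_0$, all points $a_i$ with $|a_i|\ge R+\ell$ and all
charges $q_i\in[0,q_0]$,
\begin{equation}
\bigg|\log\E\prod_{i=1}^p\prod_{j=1}^N\Big|1-\frac{z_j}{a_i}\Big|^{\beta q_i}
+\frac\beta2\sum_{i,k=1}^pq_iq_k\log\Big|1-\frac{N}{a_i\bar a_k}\Big|\,\bigg|
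\le C\ell^{-1/20}.
\end{equation}
\end{thm}

The double sum is the interaction of the charges with their images in a
conducting disc. Thus Theorem \ref{thm2} is the screening assumption of
\cite{W2}, with an error independent of $N$. It also gives, for every $\beta$,
the power law factor in the density tail predicted in \cite{CFTW}; see
\eqref{tail}. We have not tried to optimise the exponent $1/20$.

We write $B(z,r)$ for a disc, $\br z=2+|z|$ and $\delta(z)=\dist(z,D)$. We fix a
smooth radial function $0\le\theta\le1$, equal to $1$ on $B(0,1)$ and to $0$
outside $B(0,2)$, and put $\theta_s=\theta(\cdot/s)$.

\section{Potential Estimates and Shear Stress}

We have to allow for external charges. A smooth function $f:\C\to\R$ is called
\emph{admissible} if
\begin{equation}\label{adm}
|f(z)-f(w)|\le Q\log\br{z-w}\qquad\text{for all }z,w .
\end{equation}
Let $\Prob_f$ be the probability measure proportional to
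$e^{\beta\sum_jf(z_j)}\Prob$. Its expectation is $\E_f$, and its one and two
point correlation functions are $\rho_1,\rho_2$. In this section $f$ is
admissible, $N\ge N_0$, and all constants, including $N_0$, depend only on
$\beta$ and $Q$.

Let $\mu=\pi^{-1}\mathbf 1_D$, regarded also as a measure of mass $N$, and put
\[
\nu=\sum_{j}\delta_{z_j}-\mu,\qquad
\Phi(z)=\int\log|z-w|\D\nu(w),\qquad \Phi_j(z)=\Phi(z)-\log|z-z_j| .
\]
One has $\int\log|z-w|\D\mu(w)=\frac12|z|^2-\zeta(z)+\mathrm{const}$, where
$\zeta=0$ on $D$ and
\begin{equation}\label{zeta}
\zeta(z)=\tfrac12(|z|^2-N)-N\log(|z|/R)\qquad\text{for }z\notin D .
\end{equation}
In particular $\frac12\delta^2\le\zeta\le\delta^2$. The function
$U_j=\Phi_j-\zeta+f$ does not depend on $z_j$, and the conditional density of
$z_j$ given the other particles is proportional to $e^{\beta U_j}$. Note also
that $\Delta\Phi\ge-2$, $\Delta\Phi_j\ge-2$, and $\Phi\to0$ at infinity.

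\begin{prop}\label{prop1}
For every $o\in D$ there are random variables $\Phi_o\in\R$ and $T_o\ge0$, with
$\E_f\, e^{\beta T_o}\le C$, such that
\begin{equation}\label{pot}
\int_{B(z,1)}|\Phi-\Phi_o|\le C\,\big(T_o+\log\br{z-o}\big)
\qquad\text{for all }z\in\C .
\end{equation}
\end{prop}

\begin{proof}
A constant $\varrho\ge4$ will be chosen in step (3); the constants $C_1,C_2,C_3$
do not depend on it. Since moving $o$ by a bounded distance only changes $C$, we
may assume $B(o,\varrho+1)\subset D$. We write $F^\sharp(z)$ for the mean of a
function $F$ over $B(z,1)$.

(1): Let $D^+=\{\delta\le1\}$ and
$\mathcal M=\sup_z\int_{B(z,1)\cap D^+}\rho_1\le N$. Define
\[
Y=\sum_j\int_{D^+}\frac{e^{\beta[U_j(w)-U_j(z_j)]}}
{\br{w-o}^{3}\br{z_j-o}^{3}}\D w,\qquad T_o=\beta^{-1}\log(1+Y).
\]
Multiplying the density of $\Prob_f$ by the exponential replaces $z_j$ by $w$ in
that density. Therefore
\begin{equation}\label{EY}
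\E_f Y=\int_{\C}\frac{\D z}{\br{z-o}^{3}}\int_{D^+}\frac{\rho_1(w)\D w}{\br{w-o}^{3}}
\le C\mathcal M .
\end{equation}
Now fix $j$ and $w\in D$, and keep in $Y$ only the $j$-th term, integrated over
$B(w,1)$. We use Jensen's inequality, \eqref{adm}, $\zeta\le1$ on $D^+$ and
$\zeta(z_j)\ge0$, and find
\[
\Phi_j^\sharp(w)\le\Phi_j(z_j)+T_o+C\log\br{w-o}+C\log\br{z_j-o}.
\]
Moreover $\Phi^\sharp(w)\le\Phi_j^\sharp(w)+\log\br{w-z_j}$, and
$\Delta\Phi_j\ge-2$ gives
$\Phi_j(z_j)\le\Phi_j^\sharp(z_j)+\frac14=\Phi^\sharp(z_j)+\frac34$. Hence, for a
suitable $C_1$, the number
\[
\Phi_o=\max_{w\in D}\big[\Phi^\sharp(w)-C_1\log\br{w-o}\big]
\]
satisfies
\begin{equation}\label{atpart}
\Phi^\sharp(z_j)\ge\Phi_o-T_o-C_1\log\br{z_j-o}\qquad\text{for every }j .
\end{equation}

(2): We claim that
\begin{equation}\label{upper}
\Phi(z)\le\Phi_o+C_2\log\br{z-o}\qquad\text{for all }z\in\C .
\end{equation}
On $D$ this follows from $\Phi\le\Phi^\sharp+\frac14$. On $\partial D$ we have
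$\log\br{z-o}\le2\log|z-o|$, so that $\Phi-C\log|z-o|\le\Phi_o$ there. The left
hand side is subharmonic outside $D$ and tends to $-\infty$ at infinity. The
maximum principle gives \eqref{upper}.

(3): By \eqref{upper}, $\Phi\le h_j:=\Phi_o+2C_2\log\br{z_j-o}$ on $B(z_j,2)$.
The mean of $\Phi$ over this disc is at least $\Phi^\sharp(z_j)-1$, because
$\Delta\Phi\ge-2$. As $h_j-\Phi\geq0$, its mean over a unit disc contained in
$B(z_j,2)$ is at most $4(h_j-\Phi^\sharp(z_j)+1)$. With \eqref{atpart} this
shows that
\begin{equation}\label{onS}
\Phi^\sharp(z)\ge\Phi_o-4T_o-C_3\log\br{z-o}\qquad\text{on }
\Sigma=\bigcup_j\overline{B(z_j,1)} .
\end{equation}
Let $W(z)$ be the mean of $\log|z-w|$ over $w\in B(o,\varrho)$. Then
$\Delta W=2\varrho^{-2}\mathbf 1_{B(o,\varrho)}$ and
$W(z)\ge\max(\log|z-o|,\log\varrho-\frac12)\ge\frac12\log\br{z-o}$. Outside
$\Sigma$ we have $\Delta\Phi^\sharp\le-2\cdot\mathbf 1_{B(o,\varrho)}$. Choose
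$\varrho^2\ge2C_3$. Then the continuous function $\Phi^\sharp+2C_3W$ is
superharmonic outside $\Sigma$ and tends to $+\infty$ at infinity. By \eqref{onS}
it is at least $\Phi_o-4T_o$ on $\Sigma$, hence everywhere. Thus
\[
\Phi^\sharp(z)\ge\Phi_o-4T_o-C\log\br{z-o}\qquad\text{for all }z\in\C .
\]
Together with \eqref{upper} and $|x|=2x_+-x$, this proves \eqref{pot}.

(4): It remains to bound $\mathcal M$. Let $\mathcal N_z$ be the number of
particles in $B(z,1)$. If $\delta(z)\le2$, choose $o$ as above with
$|o-z|\le\varrho+3$. By \eqref{pot},
\begin{equation}\label{number}
\mathcal N_z\le4+\frac1{2\pi}\int(\Phi-\Phi_o)\,\Delta\theta(\cdot-z)\le C(1+T_o).
\end{equation}
Take expectations and use Jensen's inequality and \eqref{EY}. This gives
$\mathcal M\le C+C\log(1+C\mathcal M)$. Since $\mathcal M$ is finite, it follows
that $\mathcal M\le C$, and \eqref{EY} yields $\E_f\, e^{\beta T_o}\le C$.
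\end{proof}

The proposition will be used through three consequences, proved in Appendix A.
Put
\[
\Gamma(z,w)=\rho_2(z,w)-\rho_1(z)\mu(w)-\mu(z)\rho_1(w)+\mu(z)\mu(w),
\]
so that $\E_f\iint_{z\ne w}K\D\nu\D\nu=\iint K\Gamma$. First, with
$\omega=e^{-\beta\delta^2/4}$,
\begin{equation}\label{dens}
\rho_1(z)\le C\omega(z),\qquad|\Gamma(z,w)|\le C\omega(z)\omega(w).
\end{equation}
Next, let $B$ be a disc of radius $\lambda\ge1$ that meets $D$. Then
\begin{equation}\label{lin}
\Big|\int F\,(\rho_1-\mu)\Big|\le C\lambda^2\log\br\lambda\,\|\Delta F\|_\infty
\qquad\text{for }F\in C_c^\infty(B).
\end{equation}
Finally, let $K(z,w)$ be a finite sum of smooth functions. Suppose that each of
them is compactly supported in one variable, and that in the other variable it
is harmonic outside a fixed compact set and tends to $0$ at infinity. If
$\Delta_z\Delta_wK$ vanishes outside $B\times B$, then
\begin{equation}\label{bil}
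\Big|\iint K\Gamma+\int K(z,z)\rho_1(z)\D z\Big|\le C\log^2\br\lambda\;\tn K,
\end{equation}
where
$\tn K=\iint\sup_{B(z,1)\times B(w,1)}|\Delta_z\Delta_wK|\D z\D w$.

\medskip
We come to the second tool. The mean shear stress of range $s\ge1$ is
\begin{equation}
\tau_s(z)=\int\theta_s(z-w)\,\frac{\bar z-\bar w}{z-w}\,\Gamma(z,w)\D w .
\end{equation}
By \eqref{dens}, $|\tau_s|\le Cs^2\omega$. The next proposition shows that local
averages of $\tau_s$ are much smaller.

\begin{prop}\label{prop2}
Let $s$ be large enough, $r=s^6$ and $\xi\in\{1,i,-1,-i\}$. There is an even
probability density $\varphi_\xi$, supported in $B(0,2r)$, with the following
property. If $B(z_0,2r)\subset D$ and $|\nabla f|\le Qr^{-3}$ on this disc, then
\begin{equation}
\re\big[\xi\,(\varphi_\xi*\tau_s)(z_0)\big]\ge-Cs^{-1}\log^3s .
\end{equation}
\end{prop}

\begin{proof}
(1): Put $\varepsilon=s^{-3}$ and $b=s^2$. Use Cartesian coordinates $(x,y)$
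centred at $z_0$, oriented so that
$\re(\xi\bar z/z)=(x^2-y^2)/(x^2+y^2)$. The linear map
\[
A(x,y)=(e^{\varepsilon}y,\,e^{-\varepsilon}x)
\]
is an involution. It preserves area and the norm
$(e^{-\varepsilon}x^2+e^{\varepsilon}y^2)^{1/2}$. Let $0\le\chi\le1$ be a smooth
function of this norm, equal to $1$ where the norm is at most $r$ and to $0$
where it is at least $r+b$, with $|\nabla^j\chi|\le Cb^{-j}$ for $j=1,2$. The
region in between will be called the layer; its area is $O(rb)$. We set
$\varphi_\xi=\chi^2/\int\chi^2$.

Give the particles independent marks $t_j$, uniform on $[0,1]$, and replace
$z_j$ by $Az_j$ whenever $t_j<\chi(z_j)$. Since $\chi\circ A=\chi$, this is a
bijection of $(\C\times[0,1])^N$ that preserves Lebesgue measure. With
$g=-\log|\cdot|$, the density of $\Prob_f$ is proportional to
$e^{-\beta\mathcal H}$, where
\[
\mathcal H=\frac12\iint_{z\ne w}g(z-w)\D\nu(z)\D\nu(w)+\sum_j(\zeta-f)(z_j).
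\]
If $\mathcal H'$ is the energy after the replacement, then
$e^{-\beta(\mathcal H'-\mathcal H)}$ has mean one. By Jensen's inequality the
mean of $\mathcal H'-\mathcal H$ is nonnegative.

The term with $\zeta$ does not change. The term with $f$ changes on average by
at most $Cr^2\cdot r\cdot r^{-3}$. The Markov kernel which moves $z$ to $Az$
with probability $\chi(z)$ leaves $\mu$ invariant. So averaging over the marks
amounts to applying this kernel to $g(z-w)$ in both variables, and we obtain
\begin{equation}\label{gibbs}
\iint\chi(z)\chi(w)\,g_A(z-w)\,\Gamma+2\iint X\,\Gamma\ge-C,
\end{equation}
where
\[
g_A(z)=g(Az)-g(z),\qquad
X(z,w)=\chi(z)(1-\chi(w))\big[g(Az-w)-g(z-w)\big].
\]
The function $g_A$ is homogeneous of degree zero, and
\begin{equation}\label{gA}
g_A(z)=\varepsilon\re(\xi\bar z/z)+O(\varepsilon^2),\qquad
|\nabla^jg_A(z)|\le C\varepsilon|z|^{-j}\quad(0\le j\le4).
\end{equation}

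(2): We need an estimate for kernels $\chi(z)\tilde\chi(w)h(A'z-w)$, where
$\tilde\chi$ is $\chi$ or $1-\chi$, $A'$ is $A$ or the identity,
$|h(z)|\le C\log\br z$ and $|\nabla^jh(z)|\le C\br z^{-j}$ for $1\le j\le4$.
Expand $\Delta_z\Delta_w$ by the Leibniz rule, and consider a term in which
$n\ge1$ derivatives fall on the cutoffs. It carries a factor $b^{-n}$, and one
variable lies in the layer; for $n=4$ both do. For $n=1,2,3,4$ its integral over
$B(0,3r)^2$ is bounded by a constant times
\[
rb\cdot b^{-1},\qquad rb\cdot b^{-2}\log r,\qquad rb\cdot b^{-3}r,\qquad
(rb)^2b^{-4}\log r ,
\]
respectively. Each of these is at most $Cr^2s^{-4}\log s$. The same bounds hold
with the local supremum that appears in $\tn\cdot$.

(3): Split $X=X_0+X_1$ according to $g=\theta g+(1-\theta)g$. On the support of
$X_0$ the point $z$ is at a bounded distance from the layer. Since $\theta g$ is
integrable, \eqref{dens} gives $|\iint X_0\Gamma|\le Crb$.

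The kernel $X_1$ is smooth. For $|w|>2r$ it is harmonic in $w$, and it tends to
zero at infinity, so \eqref{bil} applies. The diagonal term is $O(rb\log r)$,
because $X_1(z,z)$ vanishes off the layer. The terms of $\Delta_z\Delta_wX_1$
with no derivative on a cutoff are bounded by
\[
C\chi(z)(1-\chi(w))\big(\br{z-w}^{-4}+\br{Az-w}^{-4}\big).
\]
The integral over $w$ decays like the inverse square of the distance from $z$ to
the layer, so these terms contribute at most $Crb$ to $\tn{X_1}$. The others
were estimated in (2). Since $rb=r^2s^{-4}$, we conclude that
\begin{equation}\label{cross}
\Big|\iint X\Gamma\Big|\le Cr^2s^{-4}\log^3s=C\varepsilon r^2s^{-1}\log^3s .
\end{equation}

(4): In the first term of \eqref{gibbs} write
$g_A=\theta_sg_A+(1-\theta_s)g_A$. The second part gives a smooth kernel that
vanishes on the diagonal. By \eqref{gA} and (2), its norm $\tn\cdot$ is at most
$C\varepsilon r^2s^{-2}$, so it contributes
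$O(\varepsilon r^2s^{-2}\log^2s)$.

In the first part we use \eqref{dens}. Replacing $g_A$ by its leading term costs
$O(\varepsilon^2r^2s^2)$. Replacing $\chi(w)$ by $\chi(z)$ matters only within a
distance $2s$ of the layer, and costs $O(\varepsilon\,rb\,s^2)$. Both errors are
$O(\varepsilon r^2s^{-1})$. Hence \eqref{gibbs} and \eqref{cross} give
\[
\varepsilon\,\re\Big[\xi\int\chi^2\tau_s\Big]\ge-C\varepsilon r^2s^{-1}\log^3s .
\]
We divide by $\varepsilon\int\chi^2\ge\varepsilon\pi r^2$ to finish the proof.
\end{proof}

\section{Screening estimates and the proof of Theorem 1}

Two more propositions lead to Theorem \ref{thm2}, and from there to Theorem
\ref{thm1}. For $v\in C_c^\infty(\C)$ we define
\[
K_v(z,w)=\frac{v(z)-v(w)}{z-w},\qquad
\mathcal A(v)=\iint K_v\Gamma+\int(\partial v)\,\rho_1 .
\]
The functional $\mathcal A$ is the quadratic term of the Ward identity. The
following estimate holds also for discs that cross the boundary.

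\begin{prop}\label{prop3}
Let $B$ be a disc of radius $\lambda\ge1$ with centre in $D$. Let $f$ be
admissible, with $|\nabla f|\le Q/\lambda$ on the doubled disc $2B$. If
$v\in C_c^\infty(B)$ and $|\nabla^jv|\le\lambda^{-1-j}$ for $0\le j\le3$, then
$|\mathcal A(v)|\le C\lambda^{-1/20}$.
\end{prop}

\begin{proof}
Take $s=\lambda^{1/18}$, so that $r=s^6=\lambda^{1/3}$.

The kernel $(1-\theta_s(z-w))K_v$ is a sum of two functions of the type allowed
in \eqref{bil}, and it vanishes on the diagonal. The function $v(z)/(z-w)$ is
harmonic in $w\neq z$, and $v(w)/(z-w)$ is harmonic in $z\neq w$. Thus
$\Delta_z\Delta_w$ of this kernel vanishes unless $s\le|z-w|\le2s$ and one of the
points lies in $B$. There it is $O(\lambda^{-2}s^{-4})$, by the Leibniz rule and
$|v(z)-v(w)|\le Cs\lambda^{-2}$. So this part of $K_v$ contributes
$O(s^{-2}\log^2\br\lambda)$.

For $|z-w|\le2s$ we have
\[
K_v(z,w)=\partial v(z)+\bar\partial v(z)\,\frac{\bar z-\bar w}{z-w}
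+O(s\lambda^{-3}).
\]
By \eqref{dens} the remainder contributes $O(s^3/\lambda)$. The contribution of
the kernel $\theta_s(z-w)\partial v(z)$, added to $\int(\partial v)\rho_1$, is
$O(s^{-2}\log^2\br\lambda)$ by \eqref{bil}. Hence
\begin{equation}\label{Atau}
\mathcal A(v)=\int(\bar\partial v)\,\tau_s+O(s^{-2}\log^2\br\lambda).
\end{equation}
For bounded $\lambda$ the claim now follows from $|\tau_s|\le Cs^2$. We may
therefore assume that Proposition \ref{prop2} applies and that $2r\le\lambda$.

Let $F$ be $\bar\partial v$ times a constant of modulus one. Taking the positive
and negative parts of its real and imaginary parts, write $F=\sum_\xi\xi F_\xi$.
Here $0\le F_\xi\le C\lambda^{-2}$, and $F_\xi$ has Lipschitz constant
$C\lambda^{-3}$. Consequently
\[
\int F_\xi\,\tau_s=\int F_\xi\;(\varphi_\xi*\tau_s)+O(s^2r/\lambda).
\]
On $\{|z|\le R-2r\}$ we apply Proposition \ref{prop2}. On the complement we use
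$|\varphi_\xi*\tau_s|\le Cs^2\varphi_\xi*\omega$. Any circle meets $B$ in a set
of length at most $2\pi\lambda$, so the complement contributes
$O(s^2r/\lambda)$. As $s^2r/\lambda=s^{-10}$, we get
$\re\int F\tau_s\ge-Cs^{-1}\log^3s$. The constant of modulus one was arbitrary,
hence $|\int(\bar\partial v)\tau_s|\le Cs^{-1}\log^3s$. With \eqref{Atau} this
proves the claim.
\end{proof}

Now let $a_i,q_i$ be as in Theorem \ref{thm2}, with $\ell_0\ge100$, and put
$d_i=|a_i|-R\ge\ell$. Let $L_i$ be the convolution of $\log|\cdot|$ with a fixed
smooth radial probability density, rescaled to have support in $B(0,d_i/4)$.
Then $L_i(z)\ge\log|z|$, with equality for $|z|\ge d_i/4$, and
$L_i(z)=\log(d_i+|z|)+O(1)$. Define
\[
f_*(z)=\sum_iq_i\big[L_i(z-a_i)-\log|a_i|\big],\qquad
G(z)=\sum_iq_i\log(1-z/a_i),
\]
with the principal branch. For $t\in[0,1]$ the function $tf_*$ is admissible,
with $Q$ depending only on $p$ and $q_0$. From now on constants may depend on
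these two numbers.

\begin{prop}\label{prop4}
Uniformly in $t\in[0,1]$,
\begin{equation}
\E_{tf_*}\sum_jf_*(z_j)=t\int|G'|^2\D\mu+O(\ell^{-1/20}).
\end{equation}
\end{prop}

\begin{proof}
(1): We first choose a vector field. Let $\Lambda(z)=\min_i|z-a_i|$. Take a
maximal family of points $c_k\in D$ such that the discs $B(c_k,\lambda_k/10)$
are disjoint, where $\lambda_k=\Lambda(c_k)/100\ge\ell/100$. Since $\Lambda$ is
$1$-Lipschitz, the discs $B(c_k,\lambda_k/4)$ cover $D$, and two discs
$B_k=B(c_k,\lambda_k)$ that meet have comparable radii. The centres with
$\lambda\le\lambda_k\le2\lambda$ lie within a distance $200\lambda$ of some $a_i$,
so there are at most $Cp$ of them. Hence
\begin{equation}\label{sumk}
\sum_k\lambda_k^{-1/20}\le C\ell^{-1/20}.
\end{equation}
Choose $\eta_k\in C_c^\infty(B_k)$ with $|\nabla^j\eta_k|\le C\lambda_k^{-j}$ for
$j\le3$ and $\sum_k\eta_k=1$ on $\bigcup_kB(c_k,\lambda_k/2)$. On $2B_k$ the
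function $G$ is holomorphic, $f_*=\re G$, and $|G^{(j)}|\le C\lambda_k^{-j}$ for
$1\le j\le4$. Put $v=\sum_k\eta_k\overline{G'}$ and $f=tf_*$. Proposition
\ref{prop3} and \eqref{sumk} give
\begin{equation}\label{Asmall}
|\mathcal A(v)|\le C\ell^{-1/20}.
\end{equation}

(2): If $P$ is the density of $\Prob_f$, then
$\sum_j\partial_{z_j}(v(z_j)P)$ has integral zero. This is the Ward identity
\begin{equation}\label{ward0}
\E_f\Big[\frac12\sum_{i\ne j}K_v(z_i,z_j)
+\sum_j\Big(\frac2\beta\,\partial v-\bar zv+2v\,\partial f\Big)(z_j)\Big]=0 .
\end{equation}
Let $z^*=z$ on $D$ and $z^*=N/\bar z$ outside $D$. Since $v=\overline{G'}$ on
$D$ and $G(0)=0$,
\[
\int\frac{\D\mu(w)}{z-w}=\overline{z^*},\qquad
\int\frac{v(w)\D\mu(w)}{z-w}=\overline{G(z^*)} .
\]
Indeed, in each identity both sides are continuous, vanish at infinity and have
the same $\bar\partial$ derivative. Also
$\frac12\iint K_v\D\mu\D\mu=\int\overline{zG'}\D\mu=0$. Inserting
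$\sum_j\delta_{z_j}=\nu+\mu$ in the double sum, \eqref{ward0} becomes
\begin{equation}\label{ward}
\int\Big[\overline{G(z^*)}+v\,\overline{(z-z^*)}\Big]\rho_1
=\frac12\mathcal A(v)+\Big(\frac2\beta-\frac12\Big)\int(\partial v)\rho_1
+t\int vG'\rho_1 .
\end{equation}

(3): Write the real part of the square bracket as $f_*(z)+\mathcal E(z)$. Both
$\mathcal E$ and $\partial v$ vanish on $D$. For $z\notin D$ let $z'=Rz/|z|$, and
note that $|z-z^*|\le2\delta(z)$.

If $\delta(z)\le\Lambda(z')/1000$, the segment $[z^*,z]$ lies in one of the discs
$B(c_k,\lambda_k/2)$. Then $\partial v(z)=0$, and Taylor's formula gives
\[
\mathcal E(z)=\re\big[G(z^*)-G(z)-G'(z)(z^*-z)\big]
=O\big(\delta(z)^2\Lambda(z')^{-2}\big).
\]
For all other $z$ we use $|\mathcal E|+|\partial v|\le C(1+\delta)$, which
follows from \eqref{adm} and $|v|+|\nabla v|\le C$. In both cases
$|\mathcal E|+|\partial v|\le C(1+\delta)^3\Lambda(z')^{-2}$. By \eqref{dens},
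\[
\int(|\mathcal E|+|\partial v|)\,\rho_1\le
C\sum_i\int_{|z'|=R}\frac{|\mathrm dz'|}{|z'-a_i|^2}
=C\sum_i\frac{2\pi R}{|a_i|^2-N}\le\frac C\ell .
\]
Finally, \eqref{lin} applied to each $\eta_k|G'|^2$ shows that
\[
\Big|\int vG'\rho_1-\int|G'|^2\D\mu\Big|\le
C\sum_k\lambda_k^{-2}\log\br{\lambda_k}\le\frac C\ell .
\]
The proposition follows from \eqref{Asmall} and the real part of \eqref{ward}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The derivative of $\log\E\,e^{t\beta\sum_jf_*(z_j)}$ with respect to $t$ is
$\beta\,\E_{tf_*}\sum_jf_*(z_j)$. Integrating Proposition \ref{prop4} we find
\[
\log\E\,e^{\beta\sum_jf_*(z_j)}=\frac\beta2\int|G'|^2\D\mu+O(\ell^{-1/20}).
\]
Expanding $G'$ in powers of $z$ gives
\[
\int|G'|^2\D\mu=\sum_{i,k}q_iq_k\sum_{n\ge1}\frac1n\Big(\frac{N}{a_i\bar a_k}\Big)^n
=-\sum_{i,k}q_iq_k\log\Big|1-\frac N{a_i\bar a_k}\Big| .
\]
The product in Theorem \ref{thm2} is at most $e^{\beta\sum_jf_*(z_j)}$, with
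equality unless some particle lies in $\bigcup_iB(a_i,d_i/4)$. By \eqref{dens}
this event has $\Prob_{f_*}$-probability at most $Ce^{-c\ell^2}$. The ratio of
the two expectations is therefore between $1-Ce^{-c\ell^2}$ and $1$, and the
theorem follows for $\ell_0$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The bounds on $\kappa_N$ are proved in Appendix B.

a): Consider any sequence with $\ell\to\infty$ and $N\ge\ell^2$. The function
\[
h=(\Psi_N^{a'},\Psi_N^a)\prod_{i,k}\Big(1-\frac N{a_i\bar a_k'}\Big)^{1/m}
\]
is holomorphic in the $2p$ variables $\alpha_i,\bar\alpha_i'$, which range over
the right half-plane. We have $|a_i|-R\ge\ell\re\alpha_i$. Theorem \ref{thm2},
with $\beta=2m$ and $q_i=1/m$, thus shows that $h\to1$ on the set
$\{\alpha'=\alpha\}$, locally uniformly.

On compact sets, all the numbers
$|1-N/(a_i\bar a_k')|=|1-e^{-\ell(\alpha_i+\bar\alpha_k')/R}|$ lie between two
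positive multiples of $\ell/R$. The Schwarz inequality
$|(\Psi_N^{a'},\Psi_N^a)|\le\|\Psi_N^{a'}\|\,\|\Psi_N^a\|$ then shows that the
sequence $h$ is locally bounded. By Montel's theorem each subsequence has a
further subsequence with a locally uniform, holomorphic limit. This limit equals
$1$ on $\{\alpha'=\alpha\}$, a totally real subset of maximal dimension, so it is
identically $1$. This proves \eqref{parta}.

b): Let $a^{(m)}$ be the list $a$ with each point repeated $m$ times. From the
definition of $\Psi_N$,
\begin{equation}\label{exact}
\gamma_p(a;a')=c_{N,p}\big[\mathsf V(a)\overline{\mathsf V(a')}\big]^m
\prod_i(a_i\bar a_i')^{m(N-p)}e^{-\frac m2(|a_i|^2+|a_i'|^2)}\,
\big(\Psi_{N-p}^{a'^{(m)}},\Psi_{N-p}^{a^{(m)}}\big).
\end{equation}
By \eqref{kappa}, the constant is
\[
c_{N,p}=\frac{N!\,Z_{N-p}}{(N-p)!\,Z_N}
=\big(1+O(N^{-1})\big)\,N^{mp^2/2}\Big(\frac eN\Big)^{mpN}
\prod_{i=1}^p\kappa_{N-i+1}.
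\]
We apply a) to $N-p$ particles and $mp$ points. The change of radius shifts the
$\alpha_i,\alpha_i'$ only by $o(1)$, and
$(a_i\bar a_k'-N+p)/(a_i\bar a_k'-N)\to1$. So the scalar product in
\eqref{exact} equals
\[
(1+o(1))\prod_i(a_i\bar a_i')^{mp}\prod_{i,k}(a_i\bar a_k'-N)^{-m}.
\]
Formula \eqref{partb} now follows from Cauchy's identity
\[
\det_{i,k}\frac{R}{a_i\bar a_k'-N}
=\frac{N^{p^2/2}\,\mathsf V(a)\overline{\mathsf V(a')}}{\prod_{i,k}(a_i\bar a_k'-N)} .
\]

c): Compare \eqref{exact} for $p=1$ with the expansion of $\gamma_1$ in the
$e_l$. The coefficients of highest degree give
\begin{equation}\label{top}
n_M=\frac{\pi M!}{m^{M+1}}\,c_{N,1}
=(1+o(1))\,\pi\sqrt{\frac{2\pi}m}\,\kappa_NN^{-(m-1)/2}.
\end{equation}
The scalar product in \eqref{exact} is the following polynomial in
$x=(N-1)/(a\bar a')$:
\[
S(x)=\sum_{k=0}^M\sigma_kx^k,\qquad
\sigma_k=\frac{n_{M-k}}{n_M}\,\frac{M!}{(M-k)!\,M^k}.
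\]
For $k=o(\sqrt N)$ the last factor tends to $1$. It remains to show that
$\sigma_k$ is asymptotic to $\binom{k+m-1}{m-1}$, the $k$-th Taylor coefficient
of $(1-x)^{-m}$.

Put $k_1=k+1$ and $x=e^{-1/k_1+i\vartheta}$ with $|\vartheta|\le\pi$. For $N-1$
particles this corresponds to $\ell=\sqrt{N-1}/k_1\to\infty$,
$\alpha=\frac12-ik_1\vartheta$ and $\alpha'=\frac12$. By a),
$(1-x)^mS(x)\to1$ uniformly for $k_1|\vartheta|\le T$, for every fixed $T$.

For general $\vartheta$ we take absolute values inside the expectation that
defines $S$, and use Theorem \ref{thm2} with two charges $q_1=q_2=\frac12$ at $a$
and $a'$. This gives
\[
|S(x)|\le C(1-|x|)^{-m/2}|1-x|^{-m/2}\le Ck_1^m(1+k_1|\vartheta|)^{-m/2}.
\]
The function $|1-x|^{-m}$ satisfies the same bound. Since $|x|^{-k}\le e$ and
$m/2>1$, Cauchy's formula yields
\[
\Big|\sigma_k-\binom{k+m-1}{m-1}\Big|
\le\frac e{2\pi}\int_{-\pi}^\pi\big|S(x)-(1-x)^{-m}\big|\D\vartheta
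\le k_1^{m-1}\big(o(1)+CT^{1-m/2}\big).
\]
The binomial coefficient is at least $k_1^{m-1}/(m-1)!$, and $T$ is arbitrary.
With \eqref{top} this proves \eqref{partc}.
\end{proof}

\appendix

\section{Estimates on the correlation functions}

This appendix derives \eqref{dens}, \eqref{lin} and \eqref{bil} from Proposition
\ref{prop1}. Bounds of the type \eqref{dens} are due to Thoma \cite{T1},
\cite{T2}; see also \cite{A}. We include a proof because we need uniformity in
$f$.

\begin{lem}
For admissible $f$ one has $\rho_1(z)\le C\omega(z)$ and
$\rho_2(z,w)\le C\omega(z)\omega(w)$. In particular \eqref{dens} holds.
\end{lem}

\begin{proof}
We have $\Delta(\Phi_j-\zeta)\ge-2$, and $f$ has bounded oscillation on unit
discs. By the submean inequality and Jensen's inequality,
$e^{\beta U_j(z)}\le C\int_{B(z,1)}e^{\beta U_j}$. Used in one and in two
variables, this gives
\[
\rho_1(z)\le C\,\E_f\,\mathcal N_z,\qquad
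\rho_2(z,w)\le C\,\E_f\,\mathcal N_z\mathcal N_w .
\]
By \eqref{number} these are bounded for $z,w\in D$.

Let $F$ be $\rho_1$, or $\rho_2(\cdot,w)$ for a fixed $w$. The function
$Fe^{\beta(\zeta-f)}$ is a positive superposition of functions
$e^{\beta\Phi_1}$. Its logarithm is therefore subharmonic outside $D$, and it is
bounded at infinity. Given $z\notin D$, put $o=(R-2)z/|z|$. On $\partial D$,
\eqref{adm} gives
\[
Fe^{\beta(\zeta-f)}\le\big(\sup_DF\big)\,e^{-\beta f(o)}\,|\cdot-\,o|^{2\beta Q}.
\]
By the maximum principle the same holds outside $D$. Using \eqref{adm} again and
$\zeta\ge\delta^2/2$,
\[
F(z)\le\big(\sup_DF\big)\,e^{-\beta\zeta(z)}\br{z-o}^{3\beta Q}
\le C\omega(z)\sup_DF .
\]
This proves the bound on $\rho_1$. For $\rho_2$ we apply it to the two variables
in turn.
\end{proof}

\begin{lem}
The estimates \eqref{lin} and \eqref{bil} hold.
\end{lem}

\begin{proof}
Let $F$ be smooth, harmonic outside a compact set, and let it tend to zero at
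infinity. Then $\int\Delta F=0$ and $2\pi F=\log|\cdot|*\Delta F$. Hence, for
$o\in B\cap D$,
\[
\int F\D\nu=\frac1{2\pi}\int(\Phi-\Phi_o)\,\Delta F .
\]
With \eqref{pot} this gives \eqref{lin}. Applying the identity in both variables,
\[
\iint K\D\nu\D\nu=\frac1{4\pi^2}\iint(\Phi(z)-\Phi_o)(\Phi(w)-\Phi_o)\,
\Delta_z\Delta_wK\D z\D w .
\]
By \eqref{pot} the right hand side is at most
$C(T_o+\log\br\lambda)^2\tn K$ in absolute value. The expectation of the left
hand side is $\iint K\Gamma+\int K(z,z)\rho_1$, and \eqref{bil} follows.
\end{proof}

\section{The density tail and the constant $\kappa_N$}

Here $f=0$ and $\beta>0$ is arbitrary. We define $\kappa_N$ by \eqref{kappa} with
$m=\beta/2$, where $Z_N$ is the normalisation of $\Prob$. Fixing one particle at
$a\notin D$ gives the identity
\[
\rho_1(a)=\kappa_N\,e^{-\beta\zeta(a)}\Big(\frac R{|a|^2}\Big)^{\beta/2}\,
\E^{(N-1)}\prod_{j=1}^{N-1}\Big|1-\frac{z_j}a\Big|^\beta ,
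\]
where the expectation refers to $N-1$ particles. By Theorem \ref{thm2}, for large
$N$ and $\delta(a)\ge\ell_0$,
\begin{equation}\label{tail}
\rho_1(a)=\kappa_N\,e^{-\beta\zeta(a)}\Big(\frac R{|a|^2-N}\Big)^{\beta/2}
\exp O\big(\delta(a)^{-1/20}\big).
\end{equation}

\begin{lem}
There are constants $0<c<C$, depending only on $\beta$, with
$c\le\kappa_N\le C$ for all $N\ge2$.
\end{lem}

\begin{proof}
It is enough to consider large $N$. The function $\rho_1$ is radial. By
\eqref{tail}, $\kappa_N$ is comparable to $\rho_1(r_2)$, where $r_2=R+\ell_0$.
The upper bound thus follows from \eqref{dens}.

For the lower bound, apply \eqref{lin} to $F=\theta_\lambda(\cdot-R+2\lambda)$,
which is supported in $D$. It gives
$\int F\rho_1\ge\lambda^2-C\log\br\lambda$. Fixing a large $\lambda$, we find a
radius $r_1\in[R-4\lambda,R]$ with $\rho_1(r_1)\ge c$.

The function $\log\rho_1(z)+\frac\beta2|z|^2$ is subharmonic and radial, hence
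convex in $\log|z|$. The same is true of $\log\rho_1+\beta\tilde\zeta$, where
$\tilde\zeta$ is given by the formula in \eqref{zeta} for all $z\ne0$. Put
$r_0=r_1^2/r_2$. The three radii are at a bounded distance from $R$, where
$\tilde\zeta$ is bounded. Therefore
\[
c^2\le\rho_1(r_1)^2\le C\rho_1(r_0)\rho_1(r_2)\le C\rho_1(r_2).\qedhere
\]
\end{proof}

\end{document}
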